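\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[english]{babel}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\n{\mathbf{n}}
\def\cp{\mathfrak{c}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{One can hear Mather's beta function\\ of an analytic convex billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two strictly convex planar domains with the same Dirichlet spectrum, one of which has analytic boundary, have the same Mather beta function. Thus the eigenvalues determine the maximal length of periodic billiard orbits of every rotation number. No genericity, symmetry or closeness to a disk is assumed. In particular, the diameter and the existence of an invariant curve of periodic orbits with a given rotation number are spectral invariants. The proof goes through scattering by the domain in the presence of an Aharonov--Bohm flux.
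\end{abstract}

\section{Introduction}

Kac's problem \cite{Kac} is to decide how much of a bounded planar domain can be recovered from the eigenvalues of its Laplacian. For convex domains it is often approached through billiards, in two steps. One first extracts lengths of periodic orbits from the eigenvalues, and then tries to recover the domain from these lengths.

Throughout, a \textit{strictly convex} domain $\Omega\subset\R^2$ is bounded and has a $\mathscr C^\infty$-smooth boundary of positive curvature. Let $L_{p,q}$ be the greatest length of a periodic orbit with $q$ reflections and winding number $p$. These numbers form the maximal marked length spectrum. They are encoded by \textit{Mather's beta function}, the continuous convex function on $[0,1]$ such that
\[
\beta_\Omega\left(\frac pq\right)=-\frac{L_{p,q}}{q}.
\]
It satisfies $\beta_\Omega(1-\rho)=\beta_\Omega(\rho)$. Rigidity results for the second step typically use lengths together with their rotation numbers, see \cite{Siburg, DKW, Fierobe}. This raises the following question about the first step: \textit{does the Laplace spectrum determine $\beta_\Omega$?}

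The classical tool is the wave trace. Its singularities at positive times lie in the closure of the set of lengths \cite{AM}, and for generic domains every length is singular \cite{PS}. This tool has two defects. A singularity does not come with a rotation number, and contributions of different orbits can cancel to arbitrarily high order \cite{KV}.

The known answers are therefore partial. Marvizi and Melrose \cite{MM} recovered the Taylor series of $\beta_\Omega$ at $0$ under a non-coincidence condition, which Zhou \cite{Zhou} recently removed. Hezari and Zelditch \cite{HZ} showed that the wave trace of a nearly circular domain is singular at each $L_{1,q}$. Popov and Topalov \cite{PT} proved that the values of $\beta_\Omega$ on KAM curves are constant along isospectral deformations. For analytic domains, Fierobe, Kaloshin and Trujillo \cite{FKT} obtained a unique continuation property of $\beta_\Omega$ within a KAM set near $0$. None of these results compares two general isospectral domains at a given rotation number, such as $2/5$, where the dynamics may be chaotic.
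\vspace{0.2cm}

We answer the question for all analytic strictly convex domains and all rotation numbers. Eigenvalues are counted with multiplicity.

\begin{theorem}
\label{thm:main}
Let $\Omega_1$ and $\Omega_2$ be strictly convex domains with the same Dirichlet spectrum. If $\partial\Omega_1$ is analytic, then
\[
\beta_{\Omega_1}(\rho)=\beta_{\Omega_2}(\rho),\qquad\forall\rho\in[0,1].
\]
\end{theorem}

Under these assumptions $\partial\Omega_2$ is analytic too, by \cite[Theorem 1]{Zhou}. This is our only use of that preprint, and it is not needed if both boundaries are assumed analytic.

Recall that $-\beta_\Omega(1/2)$ is the diameter of $\Omega$. Moreover, by Mather \cite{Mather}, $\beta_\Omega$ is differentiable at $p/q\in(0,1)$ if and only if the billiard map has a non-contractible invariant curve made of periodic orbits of rotation number $p/q$. Theorem \ref{thm:main} thus has the following consequences.

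\begin{corollary}
Domains as in Theorem \ref{thm:main} have the same diameter. If one of them has a non-contractible invariant curve of periodic orbits of rotation number $p/q$, then so does the other.
\end{corollary}

\begin{corollary}
If an analytic strictly convex domain is determined up to isometries by its beta function among analytic strictly convex domains, then it is determined by its Dirichlet spectrum among all strictly convex domains.
\end{corollary}

The proof does not use the singularities of the wave trace at periodic orbits. We treat $\Omega$ as an obstacle carrying a magnetic flux $\nu$, and consider its scattering operator $S_\nu(\kappa)$ at the imaginary frequency $i\kappa$. In Section \ref{sec:scattering} we define regularized traces $\tau_q(\nu,\kappa)$ of the powers $S_\nu(\kappa)^q$. The exponent $q$ counts reflections and the flux records the winding number. At imaginary frequency and imaginary flux, the leading contributions are all positive and cannot cancel. This gives a formula for Mather's alpha function
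\[
\alpha_\Omega(c)=\max_{\rho\in[0,1]}\big(c\rho-\beta_\Omega(\rho)\big).
\]

\begin{theorem}
\label{thm:alpha}
For any strictly convex domain $\Omega$ and any real $c$ with $|c|<|\partial\Omega|$,
\[
\alpha_\Omega(c)=\sup_{q\geq4}\ \limsup_{\kappa\to+\infty}\ \frac1{q\kappa}\log\left|\tau_q\left(\frac{i\kappa c}{2\pi},\kappa\right)\right|.
\]
\end{theorem}

The Dirichlet problem inside $\Omega$ involves no flux. Nevertheless, it determines these traces.

\begin{theorem}
\label{thm:traces}
Two analytic strictly convex domains with the same Dirichlet spectrum have the same traces $\tau_q(\nu,\kappa)$ for all $q\geq4$, $\nu\in(0,1)$ and $\kappa>0$.
\end{theorem}

To prove it, we first show that the interior spectrum determines a resolvent trace on the universal cover of the exterior of $\Omega$. This trace is an average over all fluxes. We then undo the average by studying its expansion as $\kappa\to0$.

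\begin{remark}
We do not decide whether the spectrum or $\beta_\Omega$ determines $\Omega$ itself. The method also leaves open the case of two non-analytic domains, since analyticity is essential in Section \ref{sec:cover}.
\end{remark}

\section{Acknowledgements}

Several ideas come from earlier work. The scattering matrix was used as a quantization of the billiard map in \cite{DS, EP}, and positivity at imaginary frequency was exploited by Lax and Phillips \cite{LP}. Twisting by a character to sort closed orbits by homology is classical, see \cite{PhS}. Bardos, Lebeau and Rauch \cite{BLR} applied the propagation of analytic singularities to exterior wave traces. Berry and Howls \cite{BH} proposed that high orders of the Weyl series encode periodic orbits. The branched waves below are Sommerfeld's \cite{Som}, the function $2h\sin\delta$ is the generating function of Bialy and Mironov \cite{BM}, and Lemma \ref{lemma:subaction} adapts a standard construction of weak KAM theory.

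\section{Scattering on the universal cover of the exterior}
\label{sec:scattering}

We translate each domain so that it contains the origin. After a common dilation, the closures of our domains lie in a disk $\{r<r_0\}$ with $r_0<1$. Write $L=|\partial\Omega|$, $e(\psi)=(\cos\psi,\sin\psi)$ and $e^\perp=e'$. Let $h$ be the support function of $\Omega$. Then $\int_0^{2\pi}h=L$, and $\gamma=he+h'e^\perp$ is the boundary point whose outer normal $\n$ equals $e$.

The universal cover of the exterior is the flat surface
\[
M=\{(r,\vartheta)\in(0,\infty)\times\R\,:\, re(\vartheta)\notin\Omega\}.
\]
For $\psi\in\R$, we lift $\gamma(\psi)$ and the half-plane $\Pi_\psi=\{x\cdot e(\psi)\geq h(\psi)\}$ to the region $|\vartheta-\psi|<\pi/2$ of $M$.

Put $\lambda=\kappa^2$. By a \textit{solution} we mean a solution of $\Delta u=\lambda u$. It has \textit{flux} $\nu$ if $u(r,\vartheta+2\pi)=e^{2\pi i\nu}u(r,\vartheta)$. For $\kappa>0$ the maximum principle holds on $M$ and on $\Pi_\psi$ for subsolutions which are bounded above, because $r+\sqrt{1+\vartheta^2}+C$ is a supersolution for large $C$. We denote the modified Bessel functions by $I_m$ and $K_m$.

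Consider solutions of flux $\nu$ in $M\cap\{r\leq1\}$ which vanish on $\partial M$. Let $N_\nu(\lambda)$ be the map $u|_{r=1}\mapsto\partial_ru|_{r=1}$, written in the basis $e^{im\vartheta}$, $m\in\nu+\Z$. By the Poincar\'e inequality, it is defined and holomorphic for $\lambda$ near $[0,\infty)$ and $\nu$ in a thin strip $\Sigma=\{|\im\nu|<\varepsilon_0\}$. It differs from the diagonal matrix $N^0_\nu(\lambda)$ of the round annulus $r_0<r<1$ by a matrix whose entries decay exponentially in both indices.

Let $\nu\in(0,1)$ and $\kappa>0$. For $m\in\nu+\Z$ there is a unique solution on $M$ which vanishes on $\partial M$ and has the form
\[
I_{|m|}(\kappa r)e^{im\vartheta}-\sum_{m'\in\nu+\Z}t_{m'm}K_{m'}(\kappa r)e^{im'\vartheta},\qquad r\geq1.
\]
Let $I,K,I',K'$ be the diagonal matrices formed by $I_{|m|}(\kappa r)$, $K_m(\kappa r)$ and their $r$-derivatives at $r=1$. Then
\begin{equation}
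\label{eq:t}
t=(N_\nu K-K')^{-1}(N_\nu I-I').
\end{equation}
The entries of $t$ decay faster than exponentially, so $t$ is of trace class. It is analytic in $\kappa>0$.

\begin{definition}
With $\mathbf m=\diag(m)$ and $s_\nu=e^{-i\pi\nu}\sin\pi\nu=(1-e^{-2\pi i\nu})/2i$, we set
\[
S_\nu=e^{-i\pi\mathbf m/2}\big(\sin\pi|\mathbf m|+\pi t\big)e^{-i\pi\mathbf m/2},
\qquad
\tau_q(\nu,\kappa)=\tr\Big(S_\nu^{q-4}\big(S_\nu^2-s_\nu^2\big)^2\Big),\quad q\geq4.
\]
\end{definition}

The operator $S_\nu$ is a trace class perturbation of $H_\nu=s_\nu\sgn\mathbf m$, and $H_\nu^2=s_\nu^2$. Hence $\tau_q$ is well defined. It is a linear combination of the numbers $\tr(S_\nu^k-H_\nu^k)$ with coefficients independent of $\Omega$.
\vspace{0.2cm}

To compute the kernel of $S_\nu$ we use Sommerfeld's waves. For $\omega\in\R$ and $\theta=\vartheta-\omega$, Schl\"afli's integral for $I_m$ gives
\begin{multline}
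\label{eq:sommerfeld}
U_\omega:=\int_\R I_{|m|}(\kappa r)e^{im\theta}dm
=e^{\kappa r\cos\theta}\,\mathbf 1_{|\theta|<\pi}\\
-\frac1\pi\int_0^\infty e^{-\kappa r\cosh s}\left(\frac{\pi+\theta}{(\pi+\theta)^2+s^2}+\frac{\pi-\theta}{(\pi-\theta)^2+s^2}\right)ds
\end{multline}
when $|\theta|\neq\pi$. The last term has modulus at most $e^{-\kappa r}$. The function $U_\omega$ is a smooth solution, and for bounded $r$ it is $O(\theta^{-2})$ together with its derivatives. Let $v_\omega$ be the bounded solution equal to $U_\omega$ on $\partial M$, and let $u_\omega=U_\omega-v_\omega$.

The \textit{shadow} of $\omega$ consists of the points $\gamma(\psi)\pm se^\perp(\psi)$ with $\pm(\psi-\omega)\geq\pi/2$ and $s\geq0$. At such a point we set
\[
g_\omega=\gamma(\omega\pm\tfrac\pi2)\cdot e(\omega)-\left|\int_{\omega\pm\pi/2}^\psi(h+h'')\right|-s,
\]
and outside the shadow we set $g_\omega(x)=x\cdot e(\omega)$. This is the Busemann function of the direction $\omega$. In the interior of $M$ it is $\mathscr C^1$-smooth and $|\nabla g_\omega|=1$. Its Laplacian is $-1/s$ in the shadow and $0$ elsewhere. For bounded $r$ it tends to $-\infty$ linearly in $|\vartheta-\omega|$. Moreover
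\[
g_\omega\leq g^0_\omega:=r\cos\big(\min(|\vartheta-\omega|,\pi)\big).
\]
Indeed, $g^0_\omega$ is $1$-Lipschitz and equals $g_\omega$ outside the shadow, while $g_\omega$ decreases at unit rate along the paths used in its definition.

\begin{lemma}
\label{lemma:barrier}
We have $0\leq u_\omega\leq e^{\kappa g_\omega}$ on $M$. For $\kappa\geq1$ we have $0\leq\partial_\n u_\omega\leq C\kappa e^{\kappa g_\omega}$ on $\partial M$, and
\[
\partial_\n u_\omega(\gamma(\psi))\geq2\kappa\cos(\psi-\omega)\,e^{\kappa\gamma(\psi)\cdot e(\omega)}\qquad\text{if }|\psi-\omega|<\pi/2.
\]
\end{lemma}

\begin{proof}
The function $e^{\kappa g_\omega}$ is a supersolution, and it equals $e^{\kappa x\cdot e(\omega)}$ on $\Pi_\omega$. By \eqref{eq:sommerfeld}, both $-u_\omega$ and $u_\omega-e^{\kappa g_\omega}$ are bounded above. The maximum principle gives the first claim. The second follows from the boundary gradient estimate at scale $1/\kappa$.

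For the third, let $x^*$ be the mirror image of $x\in\Pi_\psi$ in $\partial\Pi_\psi$. On $\Pi_\psi$ we have $|\vartheta-\omega|<\pi$, so the solution $u_\omega-e^{\kappa x\cdot e(\omega)}+e^{\kappa x^*\cdot e(\omega)}$ is bounded below there. It is nonnegative on $\partial\Pi_\psi$, hence on $\Pi_\psi$. As it vanishes at $\gamma(\psi)$, its normal derivative at this point is nonnegative.
\end{proof}

Define
\[
T(\omega',\omega)=\frac1{2\pi}\int_{\partial M}U_\omega\,\partial_\n u_{\omega'},
\qquad
A(\omega',\omega)=\frac2{\pi^2-(\omega'-\omega)^2}+T(\omega',\omega).
\]

\begin{lemma}
\label{lemma:kernel}
Identify a sequence $(a_m)_{m\in\nu+\Z}$ with $a(\varphi)=\sum a_me^{im\varphi}$. Then
\[
S_\nu a(\varphi')=\mathrm{p.v.}\int_\R\mathscr S(\varphi',\varphi)a(\varphi)d\varphi,
\qquad
\mathscr S(\varphi',\varphi)=\tfrac12A\left(\varphi'-\tfrac\pi2,\varphi+\tfrac\pi2\right).
\]
Moreover, if $|\omega'-\omega|>\pi$, then $u_\omega(r,\omega')/K_0(\kappa r)\to-A(\omega',\omega)$ as $r\to\infty$.
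\end{lemma}

\begin{proof}
For a bounded solution $v$ put
\[
\langle v,\omega'\rangle=\frac1{2\pi}\int_{r=1}\big(v\,\partial_rU_{\omega'}-U_{\omega'}\partial_rv\big)d\vartheta.
\]
The Wronskian of $K_m$ and $I_{|m|}$ gives $\langle K_m(\kappa r)e^{im\vartheta},\omega'\rangle=e^{im\omega'}$.

By Lemma \ref{lemma:barrier}, $u_\omega$ decays exponentially in $\vartheta$ for bounded $r$. So $v_\omega(1,\cdot)$ and its derivatives are $O(\vartheta^{-2})$, and
\[
v_\omega=\int_\R a_\omega(m)K_m(\kappa r)e^{im\vartheta}dm,\qquad r\geq1,
\]
with $a_\omega(m)K_m(\kappa)$ rapidly decreasing. By Parseval's identity, the Wronskian integral of $v_\omega$ and $v_{\omega'}$ over $r=1$ vanishes. We may therefore replace $U_{\omega'}$ by $u_{\omega'}$ in $\langle v_\omega,\omega'\rangle$ and move the integral to $\partial M$. This gives
\[
T(\omega',\omega)=\langle v_\omega,\omega'\rangle=\int_\R a_\omega(m)e^{im\omega'}dm.
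\]
Since $K_m(\kappa r)/K_0(\kappa r)$ decreases to $1$, this is also the limit of $v_\omega(r,\omega')/K_0(\kappa r)$. By \eqref{eq:sommerfeld}, $U_\omega/K_0(\kappa r)\to-2/(\pi^2-\theta^2)$ for $|\theta|>\pi$. The last claim follows.

Poisson summation gives $\sum_je^{2\pi ij\nu}U_{\omega+2\pi j}=\sum_{m\in\nu+\Z}I_{|m|}(\kappa r)e^{im(\vartheta-\omega)}$. We apply $\langle\cdot,\omega'\rangle$ to the bounded solution with these boundary values and obtain
\[
\sum_{j\in\Z}e^{2\pi ij\nu}T(\omega',\omega+2\pi j)=\sum_{m,m'}t_{m'm}e^{im'\omega'-im\omega}.
\]
Thus $\pi t$ has kernel $T/2$. Finally $\mathrm{p.v.}\int e^{-im\theta}(\pi^2-\theta^2)^{-1}d\theta=\sin\pi|m|$, and $e^{-i\pi\mathbf m/2}$ is the translation by $\pi/2$.
\end{proof}

The size of $\mathscr S$ is governed by the following function, where $y=\varphi'-\varphi$ and $\psi=(\varphi+\varphi')/2$:
\[
W(\varphi,\varphi')=
\begin{cases}
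-\int_{\varphi'}^{\varphi}h & \text{if } y\leq0,\\[2pt]
2h(\psi)\sin(y/2) & \text{if } 0\leq y\leq2\pi,\\[2pt]
-\int_{\varphi+\pi}^{\varphi'-\pi}h & \text{if } y\geq2\pi.
\end{cases}
\]
The middle line is, up to sign, the generating function of the billiard map on oriented lines. The other two correspond to rays creeping around $\Omega$.

\begin{proposition}
\label{prop:estimates}
Given $\eta\in(0,\pi/4)$, there is $C>0$ such that for all large $\kappa$:
\begin{enumerate}
\item if $y\in[\eta,2\pi-\eta]$, then $C^{-1}e^{\kappa W}\leq\mathscr S\leq C\kappa e^{\kappa W}$;
\item if $|y|\leq\eta$ or $|y-2\pi|\leq\eta$, then $\big|\mathscr S-\frac1{y(2\pi-y)}\big|\leq C\kappa e^{\eta\kappa}$;
\item if $y\notin(-\eta,2\pi+\eta)$, then $|\mathscr S|\leq C\kappa e^{\kappa W}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\omega=\varphi+\pi/2$ and $\omega'=\varphi'-\pi/2$, so that $\mathscr S=\frac1{y(2\pi-y)}+\frac12T$. By \eqref{eq:sommerfeld} and Lemma \ref{lemma:barrier},
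\[
|T|\leq C\kappa\int_{\partial M}e^{\kappa(g^0_\omega+g_{\omega'})}.
\]
The function $g^0_\omega+g_{\omega'}$ tends linearly to $-\infty$ along $\partial M$ and is at most $g^0_\omega+g^0_{\omega'}$. The latter sum is nonpositive if $|\vartheta-\omega|\geq\pi$ or $|\vartheta-\omega'|\geq\pi$. Otherwise it equals $2\sin(y/2)\,x\cdot e(\psi)$. Since $|x|\leq1$ on $\partial M$, this proves item 2 and the upper bound in item 1.

For the lower bound, use $U_\omega\geq e^{\kappa x\cdot e(\omega)}\mathbf 1_{|\theta|<\pi}-e^{-\kappa r}$ and $\partial_\n u_{\omega'}\geq0$. The term $e^{-\kappa r}$ contributes $O(\kappa)$ to $T$. In the other term we keep only an arc of length $1/\kappa$ around $\gamma(\psi)$. By the last inequality of Lemma \ref{lemma:barrier}, it contributes at least $C^{-1}e^{\kappa W}$. This dominates, because $W$ has a positive lower bound in this range.

For item 3 we assume $y\geq2\pi+\eta$, the other case being its mirror image. On $\Pi_{\omega'}$ we have $g_\omega\leq g_\omega^0\leq0$, so $u_\omega$ is bounded there. The Poisson kernel of a half-plane at height $X$ is at most $\kappa K_1(\kappa X)/\pi$. Lemmas \ref{lemma:barrier} and \ref{lemma:kernel} then give
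\[
0\leq-A(\omega',\omega)\leq\frac\kappa\pi\int_\R e^{\kappa f(s)}ds,
\qquad f(s)=h(\omega')+g_\omega\big(\gamma(\omega')+se^\perp(\omega')\big).
\]
Let $a=\varphi+\pi$ and $b=\varphi'-\pi$, so that $b\geq a+\eta$. For $s>0$ we have $f'(s)=-1$. For $s<0$, the point lies on the forward tangent ray from $\gamma(\chi)$ for some $\chi\in(\omega'-\pi,\omega')$, and $f'(s)=-\cos(\omega'-\max(\chi,a))$. Hence $f'(s)\geq\sin\eta$ for $s\leq-C$. The maximum of $f$ is attained when $\chi=b$, and it equals
\[
\gamma(a)\cdot e(\omega)+\gamma(b)\cdot e(\omega')-\int_a^b(h+h'')=-h'(a)+h'(b)-\int_a^b(h+h'')=W.
\]
The integral is therefore $O(e^{\kappa W})$.
\end{proof}

\begin{corollary}
\label{cor:extension}
For large $\kappa$, the map $\nu\mapsto\tau_q(\nu,\kappa)$ extends holomorphically from $(0,1)$ to the strip $|\im\nu|<\kappa L/2\pi$.
\end{corollary}

\begin{proof}
After conjugation by $e^{i\nu\varphi}$, the operator $S_\nu$ acts on $L^2(\R/2\pi\Z)$ by the periodization of $e^{-i\nu y}\mathscr S$. This converges in the whole strip, since $W\leq C-L|y|/2\pi$. The poles at $y=0$ and $y=2\pi$ produce the singularity $(1-e^{-2\pi i\nu})/(2\pi y)$ on the diagonal. This is the singularity of $s_\nu\mathcal H$, where the involution $\mathcal H$ multiplies $e^{ij\varphi}$ by $1$ for $j\geq0$ and by $-1$ for $j<0$. Thus $S_\nu-s_\nu\mathcal H$ has a bounded kernel, holomorphic in $\nu$. It follows that $S_\nu^2-s_\nu^2$ is a holomorphic family of Hilbert--Schmidt operators.
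\end{proof}

\section{Mather's alpha function -- proof of Theorem \ref{thm:alpha}}

We use the following classical facts, see \cite{Siburg}. For $0\leq p\leq q$, not necessarily coprime, $L_{p,q}=-q\beta_\Omega(p/q)$ is the maximum of $\sum_{i=1}^q|\gamma(\psi_{i})-\gamma(\psi_{i-1})|$ over all sequences with steps in $[0,2\pi]$ and $\psi_q=\psi_0+2\pi p$. For $0<p<q$ it is attained by a billiard orbit. Moreover $\beta_\Omega(0)=0$ and $\beta_\Omega'(0)=-L$, so the slopes of $\beta_\Omega$ lie in $[-L,L]$.

Fix $c\in(-L,L)$, and write $\alpha=\alpha_\Omega(c)$ and $c_+=\max(0,c)$. The slopes of $\beta_\Omega$ at $0$ and $1$ show that $\alpha>c_+$.

For $0\leq y\leq2\pi$ we have $W(\varphi,\varphi')=\gamma(\psi)\cdot(e^\perp(\varphi)-e^\perp(\varphi'))$. Let $(\varphi_i)$ have steps in $[0,2\pi]$ and satisfy $\varphi_{i+q}=\varphi_i+2\pi p$. With $\psi_i=(\varphi_i+\varphi_{i+1})/2$, summation by parts gives
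\begin{equation}
\label{eq:chains}
\sum_{i=1}^{q}W(\varphi_i,\varphi_{i+1})=\sum_{i=1}^qe^\perp(\varphi_i)\cdot\big(\gamma(\psi_i)-\gamma(\psi_{i-1})\big)\leq L_{p,q}\leq q\alpha-cp.
\end{equation}
The first inequality is an equality when the $e^\perp(\varphi_i)$ are the directions of the chords of a maximal orbit.

\begin{lemma}
\label{lemma:subaction}
There is a Lipschitz function $F:\R\to\R$ with
\begin{equation}
\label{eq:slopes}
F(\varphi+2\pi)=F(\varphi)-c,\qquad -h(\varphi+\pi)\leq F'(\varphi)\leq h(\varphi),
\end{equation}
such that $V(\varphi,\varphi'):=W(\varphi,\varphi')-F(\varphi')+F(\varphi)\leq\alpha$ for all $\varphi,\varphi'$.
\end{lemma}

\begin{proof}
A primitive $F_0$ of a suitable convex combination of $h$ and $-h(\cdot+\pi)$ satisfies \eqref{eq:slopes}. For $f$ satisfying \eqref{eq:slopes}, put $\mathcal Tf(\varphi')=\sup_{\varphi\in\R}\big(f(\varphi)+W(\varphi,\varphi')\big)$. By the bounds on $f'$, the supremum is attained with $0\leq y\leq2\pi$. Also, $\partial_{\varphi'}W$ always has the form $x\cdot e(\varphi')$ with $x\in\partial\Omega$. Hence $\mathcal Tf$ satisfies \eqref{eq:slopes} again.

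A chain of $n$ steps in $[0,2\pi]$ can be closed modulo $2\pi$ by one more such step. So \eqref{eq:chains} gives $\mathcal T^nF_0-n\alpha\leq F_0+C$ for all $n$. The function $F=\sup_{n\geq0}(\mathcal T^nF_0-n\alpha)$ satisfies \eqref{eq:slopes} and $\mathcal TF\leq F+\alpha$.
\end{proof}

By definition of $W$,
\[
V=-\int_{\varphi'}^\varphi(h-F')\ \text{ if } y\leq0,\qquad
V=c-\int_\varphi^{\varphi'-2\pi}\big(h(\cdot+\pi)+F'\big)\ \text{ if } y\geq2\pi.
\]
Both integrands are nonnegative and have positive averages. Thus $V\leq c_+$ in these ranges, and $V\to-\infty$ linearly in $|y|$. Choose $\eta\in(0,\pi/4)$ with $c_++3\eta<\alpha$. Since $h\leq1$ and $|F'|\leq1$,
\begin{equation}
\label{eq:strict}
V\leq c_++2\eta<\alpha-\eta\qquad\text{if } y\notin(\eta,2\pi-\eta).
\end{equation}

Let $\nu=i\kappa c/2\pi$, so that $|s_\nu|\leq e^{\kappa c_+}$. We conjugate the operator of Corollary \ref{cor:extension} by the periodic function $e^{\kappa(F(\varphi)+c\varphi/2\pi)}$, which does not change $\tau_q$. Its kernel becomes the periodization of $e^{-\kappa(F(\varphi')-F(\varphi))}\mathscr S$. Write the resulting operator as
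\[
S=S^{+}+s_\nu\mathcal H+S^{-},
\]
where $S^+$ is the part with $y\in[\eta,2\pi-\eta]$. Proposition \ref{prop:estimates}, Lemma \ref{lemma:subaction} and \eqref{eq:strict} bound the kernels, hence the Hilbert--Schmidt norms:
\[
\|S^+\|_{HS}\leq C\kappa e^{\kappa\alpha},\qquad \|S^-\|_{HS}\leq C\kappa e^{\kappa(\alpha-\eta)}.
\]
Near the pole $y=0$ we used $|e^{-\kappa(F(\varphi')-F(\varphi))}-1|\leq\kappa|y|e^{\eta\kappa}$, and similarly near $y=2\pi$. Since $\mathcal H^2=1$, the operator $S^2-s_\nu^2-(S^+)^2$ has Hilbert--Schmidt norm $O(\kappa^2e^{\kappa(2\alpha-\eta)})$. For fixed $q\geq4$ we obtain
\begin{equation}
\label{eq:main_term}
\tau_q=\tr\big((S^+)^q\big)+O\big(\kappa^qe^{\kappa(q\alpha-\eta)}\big)=O\big(\kappa^qe^{\kappa q\alpha}\big).
\end{equation}
So the supremum in Theorem \ref{thm:alpha} is at most $\alpha$.

Conversely, let $\rho\in(0,1)$ realize the maximum defining $\alpha$. By Dirichlet's theorem there are $p$ and arbitrarily large $q$ with $2L|q\rho-p|<\eta$. Then $L_{p,q}+cp>q\alpha-\eta$. A maximal orbit gives a closed chain with $\sum V=L_{p,q}+cp$. Each of its $q$ terms is at most $\alpha$, so each is greater than $\alpha-\eta$. By \eqref{eq:strict}, all its steps lie in $(\eta,2\pi-\eta)$.

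Now $\tr\big((S^+)^q\big)$ is the integral over closed chains of a positive function, which is at least $C^{-q}e^{\kappa\sum V}$. Keeping only the chains within $1/\kappa$ of the above one, we get
\[
\tr\big((S^+)^q\big)\geq(C\kappa)^{-q}e^{\kappa(L_{p,q}+cp)}.
\]
This dominates the error in \eqref{eq:main_term}. For this $q$, the upper limit in Theorem \ref{thm:alpha} is thus at least $\alpha-\eta/q$. Letting $q\to\infty$ concludes the proof.

\section{From the interior spectrum to the exterior trace}
\label{sec:cover}

In this section and the next, $\Omega_1$ and $\Omega_2$ are analytic, strictly convex and isospectral. For a quantity $X$ attached to a domain we write $[X]=X_{\Omega_1}-X_{\Omega_2}$. The heat trace expansion shows that the two areas are equal, and so are the two perimeters.

Let $G^+_\lambda$ and $G^-_\lambda$ be the kernels of $(\lambda-\Delta)^{-2}$ with Dirichlet conditions on $M$ and on $\Omega$ respectively. In the whole plane this kernel equals $1/(4\pi\lambda)$ on the diagonal. Set
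\[
Z^+(\lambda)=\int_{\R^2\setminus\Omega}\Big(G^+_\lambda(x,x)-\frac1{4\pi\lambda}\Big)dx,
\qquad
Z^-(\lambda)=\int_\Omega\Big(G^-_\lambda(x,x)-\frac1{4\pi\lambda}\Big)dx.
\]
Isospectrality gives $[Z^-]=0$.

\begin{proposition}
\label{prop:cover}
We have $[Z^+](\lambda)=0$ for all $\lambda>0$.
\end{proposition}

We first prove this up to an exponentially small error.

\begin{lemma}
\label{lemma:small}
There is $\delta>0$ such that $[Z^+](\kappa^2)=O(e^{-\delta\kappa})$ as $\kappa\to+\infty$.
\end{lemma}

\begin{proof}
The curvature $k(s)$, as a function of arc-length, is holomorphic in a strip. For $s\in[0,L]$ and $R\geq1$, let $\Delta_\varepsilon$ be the Dirichlet Laplacian of the metric
\[
\big(1+\varepsilon Yk(s+\varepsilon X)\big)^2dX^2+dY^2
\]
on the rectangle $|X|<2R$, $0<Y<2R$. Let $c_0>0$ be small. For complex $|\varepsilon|\leq c_0/R$, the coefficients of $\Delta_\varepsilon$ are holomorphic in $\varepsilon$ and within $O(c_0)$ of those of $\Delta_0$. As the rectangle is convex, $(1-\Delta_0)^{-1}:L^2\to H^2$ is bounded independently of $R$. The same then holds for $(1-\Delta_\varepsilon)^{-1}$. This operator is symmetric with respect to the complex area element, and $H^2\subset L^\infty$. So the kernel $G_{s,\varepsilon}$ of its square is uniformly bounded and holomorphic in $\varepsilon$. Hence
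\[
z_R(\varepsilon)=\int_0^L\!\int_0^R\Big(G_{s,\varepsilon}\big((0,Y),(0,Y)\big)-\frac1{4\pi}\Big)\big(1+\varepsilon Yk(s)\big)dYds
\]
is holomorphic and $O(R)$ in the disk $|\varepsilon|\leq c_0/R$.

For $\varepsilon=1/\kappa$, the rectangle is a piece of $M$ in normal coordinates, dilated by $\kappa$. For $\varepsilon=-1/\kappa$ it is a piece of $\Omega$. By finite propagation speed, modifying a surface at distance at least $d\geq1/2$ from a point changes the diagonal value of $(1-\Delta)^{-2}$ there by $O(e^{-d/2})$. We compare with the rectangle when $Y\leq R$ and with the plane when $Y\geq R$. This gives, for some $c_1>0$,
\[
\kappa^3Z^\pm(\kappa^2)=z_R(\pm1/\kappa)+O(e^{-c_1R})\qquad\text{uniformly for }\kappa\geq R/c_0.
\]
Since $[Z^-]=0$, we get $[z_R]=O(e^{-c_1R})$ on the radius $[-c_0/R,0]$. The two-constants theorem then gives $[z_R](c_0/2R)=O(e^{-c_2R})$ with $c_2>0$. It remains to take $R=c_0\kappa/2$.
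\end{proof}

To remove the error we use the following case of Sj\"ostrand's theorem on the propagation of analytic singularities.

\begin{theorem}[Sj\"ostrand \cite{Sj}]
\label{thm:sj}
Let $w$ be an extendible distribution which solves the wave equation in a relatively open subset of $\R\times M$ and vanishes on the boundary there. Then its boundary analytic wave front set is a union of maximally extended analytic rays, and $w$ is analytic up to the boundary away from the projection of this set.
\end{theorem}

Analytic rays are traced at unit speed. They consist of straight segments and arcs of $\partial M$, joined tangentially or by reflection.

\begin{lemma}
\label{lemma:laplace}
Let $B(\lambda)=4Z^++2\lambda\,\partial_\lambda Z^+-|\Omega|/(2\pi\lambda)$. For $\kappa>1$, the function $\kappa^3B(\kappa^2)$ is the Laplace transform of a distribution $b(t)$ which is supported in $t\geq0$ and analytic for $t>0$. This transform is polynomially bounded on $\re\kappa>1$.
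\end{lemma}

\begin{proof}
Let $P_\lambda$ be the Poisson operator of $M$ and $\Lambda_\lambda=-\partial_\n P_\lambda$. Green's formula gives $\partial_\lambda\Lambda_\lambda=P_\lambda^{T}P_\lambda$, hence
\[
\partial_\lambda^2\Lambda_\lambda=-2P_\lambda^T(\lambda-\Delta)^{-1}P_\lambda.
\]
The Poisson kernel $P_1(\cdot,s)$ depends continuously on $s\in\partial M$ as an element of $L^{3/2}(M)\subset H^{-1}(M)$, and $P_\lambda=P_1-(\lambda-1)(\lambda-\Delta)^{-1}P_1$. So $\partial^2_\lambda\Lambda_\lambda$ has a continuous kernel, which is holomorphic and polynomially bounded for $\re\kappa>1$.

Dilating $\Omega$ by $1+\varepsilon$ changes $Z^+(\lambda)$ into $(1+\varepsilon)^4Z^+((1+\varepsilon)^2\lambda)$. We compute the $\varepsilon$-derivative at $0$ in a second way. By Hadamard's formula, the Green function of $\lambda-\Delta$ has derivative $-\int_{\partial M}(\gamma\cdot\n)P_\lambda(x,s)P_\lambda(x',s)ds$. We apply $-\partial_\lambda$, put $x'=x$, integrate over one period in $x$ and unfold. The motion of the boundary, where $G^+_\lambda$ vanishes, adds $2|\Omega|/(4\pi\lambda)$. Therefore
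\begin{equation}
\label{eq:rellich}
B(\lambda)=\int_0^L(\gamma\cdot\n)\,\partial_\lambda^2\Lambda_\lambda(s,s)\,ds.
\end{equation}

Fix a compact interval $\mathcal I\subset(0,\infty)$ and a compact arc $J\subset\partial M$ shorter than $\min\mathcal I$. For a finite measure $f$ on $J$, let $w_f$ be the solution of the wave equation on $\R\times M$ which vanishes for $t<0$ and has boundary value $\delta(t)f$. The Laplace transform of $-\partial_\n w_f$ is $\Lambda_{\kappa^2}f$.

Follow an analytic ray backwards from a point $(t,s)\in\mathcal I\times J$. If it leaves $\partial M$, it never returns, by convexity. If it stays on the line $\partial M$ until time $0$, it travels a distance $t$ greater than the length of $J$. In both cases it avoids $\{0\}\times J$ and enters the region $t<0$, where $w_f=0$. By Theorem \ref{thm:sj}, $\partial_\n w_f$ is analytic near $\mathcal I\times J$.

The closed, convex and symmetric sets
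\[
\Big\{f:\ \sup_{\mathcal I\times J}|\partial_t^j\partial_\n w_f|\leq n^{j+1}j!\ \text{ for all } j\geq0\Big\},\qquad n\geq1,
\]
thus cover the Banach space of measures on $J$. By Baire's theorem, one of them contains a ball centered at $0$. In particular the analytic bounds are uniform over the Dirac masses $f=\delta_{s'}$, $s'\in J$.

Let $\mathcal N(t,s,s')$ be the inverse Laplace transform of $\kappa^3\partial_\lambda^2\Lambda_\lambda(s,s')$. It is a distribution in $t$ depending continuously on $(s,s')$. As $\kappa^3\partial_\lambda^2=\frac14(\kappa\partial_\kappa^2-\partial_\kappa)$, we have $\mathcal N(\cdot,\cdot,s')=-\frac14(\partial_tt^2+t)\partial_\n w_{\delta_{s'}}$. So $\mathcal N(t,s,s)$ is analytic in $t>0$, locally uniformly in $s$. The claim follows from \eqref{eq:rellich}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
The function $\partial_\lambda^2Z^+$ is bounded for $\lambda\geq1$. By interpolation, Lemma \ref{lemma:small} implies that $\kappa^3[B](\kappa^2)$ also decays exponentially. The Phragm\'en--Lindel\"of and Paley--Wiener theorems show that $[b]$ vanishes near $t=0$. Being analytic for $t>0$, it vanishes identically. Hence $[B]=0$, that is, $[Z^+]$ is a multiple of $\lambda^{-2}$. By Lemma \ref{lemma:small} this multiple is zero.
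\end{proof}

\section{Separating the fluxes -- proof of Theorem \ref{thm:traces}}

Let $Y_\nu=\diag\big(\kappa K_m'(\kappa)/K_m(\kappa)\big)$, $m\in\nu+\Z$. For real $\nu$ and $\lambda>0$, the operator $N_\nu-Y_\nu$ is positive and invertible. Define
\[
Q(\nu,\lambda)=\det\Big((N_{\nu,\Omega_2}-Y_\nu)^{-1}(N_{\nu,\Omega_1}-Y_\nu)\Big),
\qquad
\Phi(\lambda)=\int_{-1/2}^{1/2}\log Q(\nu,\lambda)\,d\nu.
\]

\begin{lemma}
\label{lemma:Phi}
The function $\Phi$ extends holomorphically to a neighborhood of $\lambda=0$.
\end{lemma}

\begin{proof}
Let $\Delta_\nu$, $\Delta_\nu^{\rm in}$ and $\Delta_\nu^{\rm out}$ be the Dirichlet Laplacians with flux $\nu$ on $\R^2\setminus\Omega$ and on its parts $r<1$ and $r>1$. Let $P$ be the Poisson operator from the circle $r=1$ to both parts. By Krein's formula,
\[
(\lambda-\Delta_\nu)^{-1}-(\lambda-\Delta_\nu^{\rm in}\oplus\Delta_\nu^{\rm out})^{-1}=P(N_\nu-Y_\nu)^{-1}P^*,
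\qquad P^*P=\partial_\lambda(N_\nu-Y_\nu).
\]
The traces of this operator for $\Omega_1$ and $\Omega_2$ thus differ by $\partial_\lambda\log Q$. We differentiate once more and integrate in $\nu$. By Floquet decomposition, the average over $\nu$ of the diagonal of $(\lambda-\Delta_\nu)^{-2}$ is $G^+_\lambda(x,x)$. The areas are equal and $\Delta_\nu^{\rm out}$ does not depend on the domain, so
\[
\Phi''(\lambda)=-[Z^+](\lambda)+\int_{-1/2}^{1/2}\big[\tr(\lambda-\Delta_\nu^{\rm in})^{-2}\big]d\nu.
\]
The first term vanishes by Proposition \ref{prop:cover}. The second is holomorphic near $0$, because $-\Delta_\nu^{\rm in}$ has a positive lower bound independent of $\nu$.
\end{proof}

We now introduce a determinant which contains both $Q$ and the traces $\tau_q$. Put
\[
p_m=\frac{\kappa I_m'(\kappa)}{I_m(\kappa)}=m+\frac{2\lambda\hat I_m'(\lambda)}{\hat I_m(\lambda)},
\qquad
\varpi_m=\frac{I_m(\kappa)}{\lambda^mI_{-m}(\kappa)}=\frac{\Gamma(1-m)\hat I_m(\lambda)}{4^m\Gamma(1+m)\hat I_{-m}(\lambda)},
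\]
where
\[
\hat I_m(\lambda)=\sum_{l\geq0}\frac{(\lambda/4)^l}{l!\,(m+1)\cdots(m+l)}.
\]
Let $\nu\in\Sigma\setminus\Z$, let $\lambda$ be small and complex, and let $x\neq0$. For $j\in\Z$, set $\sigma_j=1$ if $j\geq0$ and $\sigma_j=-1$ otherwise. Write $k_j=\sigma_j(\nu+j)$, $\mathbf e_j=e^{i(\nu+j)\vartheta}$ and $w_j=(N^0_\nu)_{jj}-p_{-k_j}$. We define a matrix $\mathcal M$ by
\begin{equation}
\label{eq:pencil}
\mathcal M\mathbf e_j=\frac1{w_j}\Big((N_\nu-p_{-k_j})-(x\lambda^j)^{\sigma_j}\varpi_{k_j}(N_\nu-p_{k_j})\Big)\mathbf e_j,
\end{equation}
and we put $D(\nu,\lambda,x)=\det\mathcal M$.

Let $\mathcal K\subset\Sigma$ be a compact set containing no nonzero integer. Uniformly in $\nu\in\mathcal K$ and $j$, we have $\hat I_{\pm k_j}=1+O(\lambda/\nu)$ and $w_j=2k_j/(1-r_0^{2k_j})+O(\lambda/\nu)$. Also, $\nu\varpi_{k_j}$ decays faster than exponentially in $|j|$. So for small $\lambda/\nu$ the entries of $\mathcal M-1$ are summable, and $D$ is well defined. The column $j=0$ is regular at $\nu=0$. For $j\neq0$, the poles at $\nu=0$ of $\Gamma(1-k_j)$ and of the coefficients of $\hat I_{-k_j}$ are simple. Hence
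\begin{equation}
\label{eq:affine}
D=D'-xD'',
\end{equation}
where $D'$ and $D''$ are holomorphic functions of $\big(\nu,\frac\lambda\nu,\frac{\lambda x}\nu,\frac\lambda{\nu x}\big)$ near $\mathcal K\times\{0\}^3$.

Let $\cp$ be the logarithmic capacity of $\Omega$, and set
\[
E_0(\nu)=\left(\frac\cp2\right)^{2\nu}\frac{\Gamma(1-\nu)}{\Gamma(1+\nu)},\qquad D_0(\nu)=D'(\nu,0,0,0).
\]

\begin{lemma}
\label{lemma:factor}
The function $D_0$ has no zero on $\mathcal K$. There is $\delta>0$ such that, if $\nu\in\mathcal K\setminus\{0\}$ and $\epsilon:=|\lambda|/(\delta|\nu|)<\delta$, then for $\epsilon\leq|x|\leq1/\epsilon$
\begin{equation}
\label{eq:factor}
D=D_0(\nu)\big(1-xE(\nu,\lambda)\big)\exp\Big(\sum_{l\in\Z}b_l(\nu,\lambda)x^l\Big).
\end{equation}
Here $E$ and $b_l$ are holomorphic, $|\log(E/E_0)|\leq1$ and $|b_l|\leq\epsilon^{|l|}$. At $\lambda=0$ we have $E=E_0$ and $b_l=0$.
\end{lemma}

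\begin{proof}
Set the three small variables in \eqref{eq:affine} equal to $0$, and let $\nu\notin\Z$. With $z=re^{i\vartheta}$, a vector $(w_ja_j)$ lies in $\ker\mathcal M$ exactly when
\[
u=\sum_{j\geq0}a_j\bar z^{-\nu-j}+\sum_{j<0}a_jz^{\nu+j}-x\varpi_\nu a_0z^\nu,\qquad r\geq1,
\]
extends to a harmonic function on $M$ vanishing on $\partial M$. Let $z=\cp\zeta+O(1)$ be the conformal map from $|\zeta|>1$ onto the exterior of $\Omega$. Such a harmonic function is a series in $\zeta^m-\bar\zeta^{-m}$, $m\in\nu+\Z$. The holomorphic part of $u$ allows only $m-\nu\leq0$, and its antiholomorphic part allows only $m-\nu\geq0$. So $u$ is a multiple of $\zeta^\nu-\bar\zeta^{-\nu}$. Comparing leading coefficients, we find that the kernel is nontrivial exactly when $xE_0=1$. By \eqref{eq:affine} the determinant equals $D_0(1-xE_0)$, with $D_0\neq0$.

For $\nu=x=0$, an element of the kernel gives a bounded harmonic function outside $\Omega$ with zero boundary values, which must vanish. Hence $D_0(0)\neq0$ as well.

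On the annulus $\epsilon\leq|x|\leq1/\epsilon$, the three small variables have modulus at most $\delta$. Thus $D'=D_0(1+O(\delta))$ and $D''=D_0E_0(1+O(\delta))$. By Rouch\'e's theorem, $D$ has exactly one zero $1/E$ in the annulus, and $E=E_0(1+O(\delta))$. The quotient $D/(D_0(1-xE))$ is $1+O(\delta)$ on both boundary circles, hence between them. The bounds on $b_l$ are Cauchy's estimates for its logarithm.
\end{proof}

We may therefore write
\[
E(\nu,\lambda)=E_0(\nu)\exp\Big(\sum_{a\geq1}f_a(\nu)\lambda^a\Big).
\]
The functions $f_a$ and the Taylor coefficients of $b_l$ in $\lambda$ are holomorphic on the connected set $\Sigma\setminus\Z$. By Cauchy's estimates on $|\lambda|<\delta^2|\nu|$, they have at most poles at $\nu=0$.

\begin{lemma}
\label{lemma:shift}
Each $f_a$ is odd. Moreover, for $l\geq1$, as formal power series in $\lambda$,
\begin{equation}
\label{eq:bl}
b_{\pm l}(\nu,\lambda)=-\frac1l\sum_{j\geq1}\lambda^{jl}E(\nu\pm j,\lambda)^{\pm l}.
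\end{equation}
\end{lemma}

\begin{proof}
For real $\nu,\lambda,x$, the matrix $N_\nu$ is Hermitian and the other factors in \eqref{eq:pencil} are real and diagonal. So $D$ is real, and so is $E$. Since $\varpi_{-m}=1/\varpi_m$, complex conjugation takes the columns at $(\nu,x)$ to nonzero multiples of the columns at $(-\nu,1/x)$. Hence $E(-\nu,\lambda)=1/E(\nu,\lambda)$, and $f_a$ is odd.

The matrices at $(\nu,x)$ and $(\nu+1,\lambda x)$ differ only in the column of $e^{i\nu\vartheta}$, by a factor proportional to $x$. So $D(\nu,\lambda,x)$ equals $xD(\nu+1,\lambda,\lambda x)$ up to a nonzero factor independent of $x$. Fix $\nu$ and $n\geq1$, and apply Lemma \ref{lemma:factor} at $\nu,\dots,\nu+n$. For small $\lambda$, the zeros of $D(\nu,\lambda,\cdot)$ in $|\lambda|^{-1/2}\leq|x|\leq|\lambda|^{-n-1/2}$ are simple. They are the points $x_j=\lambda^{-j}/E(\nu+j,\lambda)$, $1\leq j\leq n$, and $x\partial_x\log D=O(1)$ on the outer circle. The residue theorem gives
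\[
lb_l=\frac1{2\pi i}\oint_{|x|=|\lambda|^{-1/2}}x^{-l}\,d\log D=-\sum_{j=1}^nx_j^{-l}+O\big(|\lambda|^{l(n+1/2)}\big).
\]
This is \eqref{eq:bl} for $b_l$. The same argument with $x^l$ on the circles $|x|=|\lambda|^{1/2}$ and $|x|=|\lambda|^{n+1/2}$ gives $b_{-l}$.
\end{proof}

We will show that a difference between the two functions $E$ would create a logarithmic singularity of $\Phi$ at $0$. For large $\ell$, let $\mathcal C_\ell$ be the path from $-1/2$ to $1/2$ which follows the real axis, except for an upper half-circle of radius $1/(4\ell)$ around $0$. Put
\[
\Theta_\ell(\nu)=\nu\ell+\frac12\log\frac{\Gamma(1+\nu)}{\Gamma(1-\nu)},
\qquad
J_f(\ell)=\int_{\mathcal C_\ell}f(\nu)\coth\Theta_\ell(\nu)\,d\nu.
\]
The function $\Theta_\ell=\nu(\ell+O(1))$ is odd, and $\coth\Theta_\ell$ is uniformly bounded on $\mathcal C_\ell$.

\begin{lemma}
\label{lemma:J}
Let $f$ be odd and meromorphic near $[-1/2,1/2]$, with no pole except possibly at $0$. Assume that $f(\nu)\sim f_*\nu^j$ at $0$, with $f_*\neq0$. If $j=-1$, then $J_f(\ell)\sim2f_*\log\ell$. Otherwise $J_f(\ell)-C'\sim C''\ell^{-j-1}$ for some constants $C'$ and $C''\neq0$.
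\end{lemma}

\begin{proof}
We substitute $y=\nu\ell$. If $j\geq1$, the path can be straightened. Dominated convergence gives the result with $C'=2\int_0^{1/2}f$ and $C''=2f_*\int_0^\infty y^j(\coth y-1)dy$. If $j=-1$, then $J_f=2\int_{1/\ell}^{1/2}f+O(1)$. If $j\leq-3$, then $\ell^{j+1}J_f$ tends to $f_*\int y^j\coth y\,dy$, taken along the real axis indented above $0$. By residues this limit is $2\pi if_*\sum_{n\geq1}(\pi in)^j\neq0$.
\end{proof}

\begin{proposition}
\label{prop:E}
The domains $\Omega_1$ and $\Omega_2$ have the same function $E$.
\end{proposition}

\begin{proof}
Let $\lambda>0$ be small. Put $\ell_i=\log(2/(\cp_i\kappa))$, where $\cp_i$ is the capacity of $\Omega_i$, and $\ell=\ell_1$. For $\Omega_i$ we then have $\lambda^\nu E_0=e^{-2\Theta_{\ell_i}}$.

We first move the integral defining $\Phi$ to $\mathcal C_\ell$. Let $u$ vanish on $\partial\Omega_i$, or on the unit circle. We use the Poincar\'e inequality in the variable $\log r$ for $r\leq1/\kappa$, and $r^{-2}\leq\lambda$ for $r\geq1/\kappa$. This gives
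\[
\int r^{-2}|u|^2dx\leq4\ell^2\int\big(|\partial_ru|^2+\lambda|u|^2\big)dx
\]
over the exterior. An imaginary part of the flux lowers the real part of the quadratic form by $(\im\nu)^2\int r^{-2}|u|^2$. So these exterior problems are coercive for $|\im\nu|<1/(2\ell)$. In this strip $Y_\nu$ is holomorphic and $N_\nu-Y_\nu$ is invertible. Hence $\log Q$ is holomorphic there, and the path can be moved.

Recall that $I_{-k}-I_k=\frac2\pi\sin(\pi k)K_k$. For $x=\lambda^\nu$, the column \eqref{eq:pencil} is therefore $(N_\nu-Y_\nu)\mathbf e_j$ times a factor independent of the domain. On $\mathcal C_\ell$ we have $\lambda^{1/2}\leq|x|\leq\lambda^{-1/2}$ and $\epsilon=O(\lambda\ell)$, so \eqref{eq:factor} applies. Thus $Q=D_{\Omega_1}/D_{\Omega_2}$ there, and
\begin{equation}
\label{eq:Phi}
\Phi(\lambda)=\text{const}+\int_{\mathcal C_\ell}\Big(\big[\log(1-\lambda^\nu E)\big]+\sum_{l\in\Z}[b_l]\lambda^{l\nu}\Big)d\nu.
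\end{equation}

On $\mathcal C_\ell$ we have $E/E_0=1+O(\lambda\ell)$, $b_0=O(\lambda\ell)$ and $|b_l\lambda^{l\nu}|\leq(C\lambda^{1/2}\ell)^{|l|}$. Since $\partial_\ell\log(1-e^{-2\Theta_\ell})=\nu(\coth\Theta_\ell-1)$, we get
\[
\Phi(\lambda)=\text{const}+\int_{\ell_2}^{\ell_1}J_f(\ell')\,d\ell'+O(\lambda^{1/4}),\qquad\text{where } f(\nu)=\nu.
\]
The difference $\ell_1-\ell_2$ is independent of $\lambda$. If it were nonzero, Lemma \ref{lemma:J} would make $\Phi(\lambda)-\Phi(0)$ of exact order $\ell^{-2}$, contradicting Lemma \ref{lemma:Phi}. Hence $\cp_1=\cp_2$ and $[E_0]=0$.

Assume now that $[f_a]\not\equiv0$ for some $a\geq1$. Take the least such $a$ and put $f=[f_a]$. By \eqref{eq:bl}, for $l\neq0$ the function $[b_l]$ vanishes to order at least $|l|+a$ at $\lambda=0$. The Schwarz lemma on $|\lambda|<\delta^2|\nu|$ gives $|[b_l]|\leq2\epsilon^{|l|}(\epsilon/\delta)^a$. So the terms $l\neq0$ contribute $O(\lambda^{a+1/4})$ to \eqref{eq:Phi}.

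The Taylor coefficients of $[b_0]$ have no pole near $[-1/2,1/2]$ except at $0$, so their integrals over $\mathcal C_\ell$ do not depend on $\ell$. Thus $[b_0]$ contributes a polynomial in $\lambda$ plus $O((\lambda\ell)^{a+1})$. Finally,
\[
\big[\log(1-\lambda^\nu E)\big]=\tfrac12\lambda^af(\nu)\big(1-\coth\Theta_\ell\big)+O\big((\lambda\ell)^{a+1}\big),
\]
and $\int_{\mathcal C_\ell}f$ does not depend on $\ell$.

Since $\Phi$ is holomorphic at $0$, we conclude that $\lambda^aJ_f(\ell)$ is a polynomial in $\lambda$ up to $O(\lambda^{a+1/4})$. As $J_f$ grows at most like a power of $\ell$, this forces $J_f(\ell)=\text{const}+O(e^{-\ell/2})$. But $f$ is odd by Lemma \ref{lemma:shift}, and its germ at $0$ is nonzero because $\Sigma\setminus\Z$ is connected. This contradicts Lemma \ref{lemma:J}.
\end{proof}

We can now prove Theorem \ref{thm:traces}. Fix $\nu\in(0,1)$ and let $\lambda>0$ be small. By Proposition \ref{prop:E} and \eqref{eq:bl}, we have $[b_l]=0$ for all $l\neq0$. By \eqref{eq:factor}, the quotient $D_{\Omega_1}/D_{\Omega_2}$ does not depend on $x$.

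Take $x=\lambda^\nu/\mu$ with $\mu$ close to $1$. The $j$-th column of $\mathcal M$ is built from
\[
I_{-k_j}-\mu^{-\sigma_j}I_{k_j}=\frac2\pi\sin(\pi k_j)\big(K_{k_j}+d_jI_{k_j}\big),
\qquad d_j=\frac{\pi(1-\mu^{-\sigma_j})}{2\sin\pi k_j}.
\]
Let $d=\diag(d_j)$. By \eqref{eq:t}, $\mathcal M$ equals $(N_\nu K-K')(1+td)$ times a diagonal matrix independent of $\mu$. Conjugation by a diagonal matrix does not change principal minors, so
\[
\det(1+td)=\frac{D(\nu,\lambda,\lambda^\nu/\mu)}{D(\nu,\lambda,\lambda^\nu)}.
\]
The right-hand side is the same for both domains. With $s=s_\nu(1+\mu)/(1-\mu)$ we have $d=\pi e^{-i\pi\mathbf m}(H_\nu-s)^{-1}$, and hence
\[
\log\det(1+td)=\log\det\big((H_\nu-s)^{-1}(S_\nu-s)\big)=-\sum_{k\geq1}\frac{\tr(S_\nu^k-H_\nu^k)}{ks^k}
\]
for large $s$. So the numbers $\tr(S_\nu^k-H_\nu^k)$ agree for the two domains when $\kappa$ is small. By analyticity they agree for all $\kappa>0$, and so do the traces $\tau_q$.

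\section{Proof of Theorem \ref{thm:main}}

As recalled in the introduction, both boundaries are analytic. They have the same perimeter $L$. By Theorem \ref{thm:traces} and Corollary \ref{cor:extension}, for large $\kappa$ the traces $\tau_q(\nu,\kappa)$ of the two domains agree in the whole strip $|\im\nu|<\kappa L/2\pi$. Theorem \ref{thm:alpha} then gives $\alpha_{\Omega_1}=\alpha_{\Omega_2}$ on $(-L,L)$. Each $\beta_{\Omega_i}$ is convex with slopes in $[-L,L]$, so
\[
\beta_{\Omega_i}(\rho)=\sup_{|c|<L}\big(c\rho-\alpha_{\Omega_i}(c)\big),\qquad\rho\in[0,1].
\]
Therefore $\beta_{\Omega_1}=\beta_{\Omega_2}$. \qed

\end{document}
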